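\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem}{Main result}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Pp}{\mathcal P}
\newcommand{\F}{\mathcal F}
\newcommand{\J}{\mathcal J}
\newcommand{\dm}{\operatorname{dist}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\bx}{\boldsymbol x}
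\newcommand{\balpha}{\boldsymbol\alpha}
\newcommand{\sel}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\newcommand{\avg}{\frac1N\sum_{i=1}^N}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\title[Optimal rate for closed-loop Nash equilibria]{The optimal rate of convergence of closed-loop Nash equilibria via recoupled shadow deviations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We find the rate at which closed-loop Nash equilibria of $N$-player stochastic differential games approach mean field equilibria. The data are bounded and Lipschitz, and no monotonicity, uniqueness or smallness is assumed. Every $\eps$-Nash equilibrium lies within $Cr_{N,d}$ of a weak mean field $(\eps+Cr_{N,d})$-equilibrium, where $r_{N,d}$ is the empirical-measure rate, and conversely. This rate is optimal in every dimension. We also determine how much idiosyncratic noise the convergence needs. Approximate Nash equilibria approach the first-order mean field game if the viscosity vanishes while staying above a large multiple of $1/\log N$, and they can fail to do so below a small multiple. The proofs use the recoupled shadow flows of Munoz in two directions. A Fokker--Planck flow shadows the players, and $N$ unilateral deviations, weighted by their likelihood ratios, together shadow an arbitrary mean field deviation. The rate persists under additive common noise.
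\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The convergence problem}
Mean field games were introduced in \cite{HMC,LL} to describe Nash equilibria among many weakly interacting players. In the model considered here, player $i\in\{1,\dots,N\}$ controls a state on the torus $\T^d$,
\begin{equation}\label{eq:sde}
 dX^i_t=b(X^i_t,\mu^N_t,\alpha^i_t)\,dt+\sqrt{2\kappa}\,dW^i_t,
 \qquad \mu^N_t:=\avg\delta_{X^i_t},
\end{equation}
and minimizes
\begin{equation}\label{eq:cost}
 J^i(\balpha)=\E\bigg[\int_0^TL(X^i_t,\mu^N_t,\alpha^i_t)\,dt+G(X^i_T,\mu^N_T)\bigg].
\end{equation}
Strategies are \emph{closed-loop}: each $\alpha^i$ is a function of the past states of all the players. A deviation by one player can therefore change the behavior of all the others. In the mean field game, by contrast, a player optimizes against a flow of measures that she cannot influence. The convergence problem asks whether, and how accurately, the second model describes the first.

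Cardaliaguet, Delarue, Lasry and Lions \cite{CDLL} obtained convergence with a rate for smooth monotone data, by means of a classical solution of the master equation. Mou and Zhang \cite{MZ} weakened the smoothness and kept the monotonicity. Further quantitative results rest on monotonicity, smallness or dissipativity conditions; see \cite{PT,CJR,JM,BH}. Such conditions make the mean field equilibrium unique.

The general case was first treated by Lacker \cite{Lac20}, after the open-loop results of \cite{Lac16,Fis}. He proved that every limit point of approximate closed-loop equilibria is a \emph{weak} mean field equilibrium, in which the flow of measures may be random even without common noise. Lacker and Le Flem \cite{LLF} and Djete \cite{Dje} added common noise and proved converse statements. See \cite{CD} for a recent account. These theorems are proved by compactness, and to our knowledge no rate has been published in their generality.

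For the cooperative problem, the corresponding question was recently settled by Munoz \cite{Mun}, following \cite{DDJ}. With Lipschitz costs, the values converge at the \emph{empirical-measure rate} \cite{AKT,FG,BL}
\begin{equation}\label{eq:rate}
 r_{N,d}:=\begin{cases}N^{-1/2},&d=1,\\ N^{-1/2}\sqrt{\log(1+N)},&d=2,\\ N^{-1/d},&d\geq3,\end{cases}
\end{equation}
and this is optimal for $d\geq2$. That paper does not study games.

\subsection{Main result: the optimal rate}
We prove a quantitative form of Lacker's theorem and of its converse. The \emph{defect} of an approximate equilibrium is the largest gain available from a deviation, averaged over the population.

\begin{maintheorem}
Let $b,L,G$ be bounded and Lipschitz in $(x,m)$, and satisfy the convexity condition of \cite{Lac20}. Fix $\kappa>0$. The empirical measure of every closed-loop Nash equilibrium with defect $\eps$ is within $Cr_{N,d}$ of a weak mean field equilibrium with defect $\eps+Cr_{N,d}$. Conversely, every weak mean field equilibrium with defect $\eps$ is followed within $Cr_{N,d}$ by a Nash equilibrium with defect $\eps+Cr_{N,d}$, if the players observe its source of randomness. The rate cannot be improved in any dimension.
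\end{maintheorem}

The precise statements are Theorems~\ref{thm:direct} and~\ref{thm:converse} and Proposition~\ref{prop:optimal}. The equilibria need not be symmetric, Markovian or unique. Approximate mean field equilibria are the right objects of comparison, because the distance to the exact ones does not tend to zero uniformly over this class of data (Proposition~\ref{prop:optimal}(b)). In dimension one the exponent $1/2$ is optimal for games, whereas cooperating particles reach $4/7$ \cite{Mun}.

\subsection{Main result: the critical noise level}
The limit theorems of \cite{Lac20,LLF,Dje} need a fixed nondegenerate noise, which hides the deviations of a single player. For deterministic games, convergence is known for open-loop equilibria \cite{FS}. Our constants are of size $e^{C/\kappa}$, and this dependence identifies the noise level at which closed-loop equilibria cease to be described by a mean field game.

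\begin{maintheorem}[vanishing noise]
Let $b(x,m,a)=a$ and $\kappa=\kappa_N\to0$. If $\kappa_N\geq C_*/\log N$, then Nash equilibria with vanishing defect are asymptotically equilibria of the first-order mean field game. If $\kappa_N\leq c_*/\log N$, this fails for a game with smooth monotone data, even for Nash equilibria with defect $O(1/N)$.
\end{maintheorem}

See Theorem~\ref{thm:threshold}. The counterexample uses trigger strategies, in the spirit of the ergodic folk theorem of Cardaliaguet and Rainer \cite{CR}. The principle that noise keeps most players from being influential goes back to \cite{FLP,AS}.

\subsection{Strategy of the proofs}
Fix a Nash equilibrium. We need an exact solution of the Fokker--Planck equation close to $\mu^N$, and we must show that no mean field deviation from it is profitable. There are three steps.

\smallskip
\emph{(i) A flow shadows the players.}
This step is the construction of \cite{Mun}, adapted to the drift $b(x,m,a)$. A continuous mass is split into $N$ pieces, and each piece uses the realized actions of one player. On a fine time grid the pieces are reassigned by optimal transport. The mismatch between the two fluxes is then bounded by the distance between the two measures, and heat smoothing closes a Gr\"onwall estimate.

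\smallskip
\emph{(ii) All deviations are placed on one probability space.}
By Girsanov's theorem, a deviation of player $i$, including the reaction of the others, amounts to a likelihood ratio $\zeta^i$. Following Lacker \cite{Lac20}, we average over the deviating player. This produces the weighted measure $\eta_t=\frac1N\sum_i\zeta^i_t\delta_{X^i_t}$ under the equilibrium law.

\smallskip
\emph{(iii) The deviations shadow a flow.}
This is the new step. A mean field deviation is a flow $m$ with an action field $\gamma$. One cannot simply ask player $i$ to use $\gamma_t(X^i_t)$. The field is only measurable and may depend on the positions of the players, so its values at those $N$ points need have no relation to $m$. We instead transport $m_t$ optimally onto $\eta_t$, and let player $i$ use the average of $\gamma_t$ over the mass she receives. Her share is proportional to the likelihood ratio of her own deviation. Thus the $N$ deviations are designed jointly, although only one is played at a time. We show that $\eta$ follows $m$ at the rate $r_{N,d}$, with no regularization of $\gamma$. Steering a system along a guide in this way is reminiscent of the Krasovskii--Subbotin method; see \cite{Ave}.

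\subsection{Organization of the paper}
Section~\ref{sec:setting} contains the definitions and statements. Section~\ref{sec:tracking} proves a shadowing estimate for weighted particles, and Section~\ref{sec:shadows} applies it to the two constructions. Theorems~\ref{thm:direct} and~\ref{thm:converse} are proved in Section~\ref{sec:comparison}, and Theorem~\ref{thm:threshold} in Section~\ref{sec:threshold}. Section~\ref{sec:common} treats common noise. The appendices contain the measurable selections and the examples showing optimality.

\section{Setting and main results}\label{sec:setting}

\subsection{Notation}
We write $\dm$ for the distance on $\T^d=\R^d/\Z^d$, $d_1$ for the $1$-Wasserstein distance on $\Pp(\T^d)$, and $m^N_{\bx}=\frac1N\sum_i\delta_{x^i}$. For a finite signed measure $z$, put $\ip\varphi z=\int\varphi\,dz$ and
\[
 \|z\|_*:=\sup\Big\{\ip\varphi z:\ \Lip(\varphi)\leq1,\ \int_{\T^d}\varphi\,dx=0\Big\}.
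\]
These test functions are bounded by $\sqrt d$, and $\|m-m'\|_*=d_1(m,m')$ for probability measures. The heat semigroup $P_\tau=e^{\tau\Delta}$ satisfies, for $1$-Lipschitz $\varphi$,
\begin{equation}\label{eq:heat}
 \|P_\tau\varphi-\varphi\|_\infty\leq C\sqrt\tau,\qquad
 \|\nabla P_\tau\varphi\|_\infty\leq1,\qquad
 \Lip(\nabla P_\tau\varphi)\leq C\tau^{-1/2}.
\end{equation}
A \emph{basis} is a filtered probability space satisfying the usual conditions. We write $\|\cdot\|_2$ for the $L^2$ norm of a random variable and $\mathcal E$ for the stochastic exponential. Constants $C$ depend only on $d$, $T$ and the number $M$ below. The symbol $C_\kappa$ stands for a quantity of the form $Ce^{C/\kappa}$, with $\kappa\in(0,1]$. Both may change from line to line.

\subsection{The two games}
The following assumption is in force throughout.

\begin{assumption}\label{ass}
The action set $A$ is a compact metric space.
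\begin{enumerate}[label=\textup{(A\arabic*)},leftmargin=3em]
\item The maps $(b,L):\T^d\times\Pp(\T^d)\times A\to\R^d\times\R$ and $G:\T^d\times\Pp(\T^d)\to\R$ are continuous. Each of $b,L,G$ is bounded by $M$ and is $M$-Lipschitz in $(x,m)$ for $\dm+d_1$, uniformly in $a$.
\item For each $(x,m)$, the set $\{(b(x,m,a),\ell):a\in A,\ \ell\geq L(x,m,a)\}$ is convex.
\end{enumerate}
\end{assumption}

Condition (A2) holds if $A\subset\R^d$ is convex, $b=a$ and $L$ is convex in $a$. It also holds for relaxed actions. It provides a Borel map $\sel:\T^d\times\Pp(\T^d)\times\Pp(A)\to A$ such that (Lemma~\ref{lem:selection})
\begin{equation}\label{eq:selector}
\begin{split}
 b\big(x,m,\sel(x,m,\lambda)\big)&=\int_Ab(x,m,a)\,\lambda(da),\\
 L\big(x,m,\sel(x,m,\lambda)\big)&\leq\int_AL(x,m,a)\,\lambda(da).
\end{split}
\end{equation}

\emph{The $N$-player game.} Fix a basis $(\Omega^0,(\F^0_t),\Prob^0)$, the \emph{public signal}, and $\F^0_0$-measurable initial positions $X^i_0$. The signal may be trivial. Let $(\Omega,(\F_t),\Q)$ be the usual augmentation of its product with the Wiener space of $N$ independent $d$-dimensional Brownian motions $B^i$. Set $X^i_t=X^i_0+\sqrt{2\kappa}B^i_t$.

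A \emph{strategy} is an $A$-valued progressive process on $\Omega$, that is, a nonanticipating function of the signal and of all the states. A profile $\balpha=(\alpha^1,\dots,\alpha^N)$ defines the law
\[
 \frac{d\Prob^{\balpha}}{d\Q}
 =\mathcal E\bigg(\frac1{\sqrt{2\kappa}}\sum_{i=1}^N\int_0^\cdot b(X^i_t,\mu^N_t,\alpha^i_t)\cdot dB^i_t\bigg)_T .
\]
Under $\Prob^{\balpha}$, equation \eqref{eq:sde} holds with independent Brownian motions $W^i$, and the signal keeps its law. The costs are \eqref{eq:cost} under $\Prob^{\balpha}$, and $\bar J:=\frac1N\sum_iJ^i$. We call $\balpha$ an \emph{$\eps$-Nash equilibrium} if
\begin{equation}\label{eq:nash}
 \bar J(\balpha)\leq\avg J^i(\hat\alpha^i,\balpha^{-i})+\eps
 \qquad\text{for all strategies }\hat\alpha^1,\dots,\hat\alpha^N .
\end{equation}
This holds in particular if no player can gain more than $\eps$.

\emph{The mean field game.} Fix $\kappa\in[0,1]$, $m_0\in\Pp(\T^d)$ and a basis. A \emph{flow} is a continuous adapted $\Pp(\T^d)$-valued process. A \emph{field} is an $A$-valued map $\gamma_t(\omega,y)$, measurable for the product of the progressive and Borel $\sigma$-algebras. Given a flow $\nu$, a pair $(m,\gamma)$ of a flow and a field is \emph{admissible against $\nu$} if $m$ starts from $m_0$ and, almost surely,
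\begin{equation}\label{eq:FP}
 \partial_tm_t=\kappa\Delta m_t-\diver\big(b(\cdot,\nu_t,\gamma_t)\,m_t\big)
\end{equation}
in the sense of distributions. Its cost is
\[
 \J(m,\gamma\,|\,\nu):=\E\bigg[\int_0^T\ip{L(\cdot,\nu_t,\gamma_t)}{m_t}\,dt+\ip{G(\cdot,\nu_T)}{m_T}\bigg].
\]
A \emph{mean field $\eps$-equilibrium} is a pair $(\nu,\beta)$, admissible against $\nu$, such that
\[
 \J(\nu,\beta\,|\,\nu)\leq\J(m,\gamma\,|\,\nu)+\eps
 \qquad\text{for all }(m,\gamma)\text{ admissible against }\nu .
\]
For $\eps=0$ and a trivial basis, this is the classical notion. In general it is an Eulerian version of the weak equilibria of \cite{Lac20,LLF}, with the filtration as the common information. The case $\kappa=0$ is the \emph{first-order} game.

\subsection{Main results}

\begin{theorem}\label{thm:direct}
Let $\kappa\in(0,1]$, $N\geq1$, $m_0\in\Pp(\T^d)$, and put $\rho:=r_{N,d}+\|d_1(\mu^N_0,m_0)\|_2$. For every $\eps$-Nash equilibrium $\balpha$ there is a mean field $(\eps+C_\kappa\rho)$-equilibrium $(\nu,\beta)$ on $(\Omega,(\F_t),\Prob^{\balpha})$, starting from $m_0$, such that
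\begin{equation}\label{eq:close}
 \sup_{t\leq T}\big\|d_1(\mu^N_t,\nu_t)\big\|_2\leq C_\kappa\rho,
 \qquad
 \big|\bar J(\balpha)-\J(\nu,\beta\,|\,\nu)\big|\leq\eps+C_\kappa\rho .
\end{equation}
\end{theorem}

We have $\rho=r_{N,d}$ if $m_0=\mu^N_0$, and $\rho\leq Cr_{N,d}$ if the initial positions are independent samples from $m_0$ \cite{BL}.

\begin{theorem}\label{thm:converse}
Let $\kappa\in(0,1]$, $\bx\in(\T^d)^N$, and let $(\nu,\beta)$ be a mean field $\eps$-equilibrium starting from $m^N_{\bx}$. Take its basis as the public signal. Then the game started from $\bx$ has an $(\eps+C_\kappa r_{N,d})$-Nash equilibrium $\balpha$ for which \eqref{eq:close} holds with $\rho=r_{N,d}$.
\end{theorem}

\begin{proposition}[Optimality]\label{prop:optimal}
Let $\kappa=1$ and let all players start at $0$. There is $c>0$ such that the following hold for all large $N$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.6em]
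\item For every $d\geq1$ there is a game, independent of $N$, with an exact Nash equilibrium such that $\eps+\E\,d_1(\mu^N_T,\nu_T)\geq c\,r_{N,d}$ for every mean field $\eps$-equilibrium starting from $\delta_0$, however the two are coupled.
\item For $d\geq3$ there are games, with $M$ independent of $N$, having exact Nash equilibria such that $\E\,d_1(\mu^N_T,\nu_T)\geq c$ for every such $\eps$-equilibrium with $\eps\leq c\,r_{N,d}$.
\end{enumerate}
\end{proposition}

Part (b) shows that for $d\geq3$ the defect in Theorem~\ref{thm:direct} is optimal on its own, even if a much larger distance is tolerated.

\begin{theorem}[The critical noise level]\label{thm:threshold}
Let $A\subset\R^d$, $b(x,m,a)=a$, and $m_0=\mu^N_0=m^N_{\bx}$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.6em]
\item For every $\eps$-Nash equilibrium with viscosity $\kappa\in(0,1]$, there is an $\eps'$-equilibrium $(\nu^0,\beta^0)$ of the first-order game with
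\[
 \eps'=\eps+C\sqrt\kappa+Ce^{C/\kappa}r_{N,d},
 \qquad \sup_{t\leq T}\E\,d_1(\mu^N_t,\nu^0_t)\leq C\sqrt\kappa .
\]
In particular, there is $C_*=C_*(d,T,M)$ such that both quantities vanish as $N\to\infty$ if $\eps_N\to0$, $\kappa_N\to0$ and $\kappa_N\geq C_*/\log N$.
\item For every $d$ there are $c_*,c>0$ and a game with smooth data, with $L=\frac12|a|^2$ and a Lasry--Lions monotone $G$, with the following property. For all large $N$ and all $0<\kappa\leq c_*/\log N$, it has a $(C/N)$-Nash equilibrium such that $\eps+\E\,d_1(\mu^N_T,\nu_T)\geq c$ for every mean field $\eps$-equilibrium with viscosity $\kappa$ or $0$.
\end{enumerate}
\end{theorem}

\begin{remark}
By (b), the factor $e^{C/\kappa}$ in Theorem~\ref{thm:direct} cannot be replaced by $e^{o(1/\kappa)}$. We do not match the constants $c_*$ and $C_*$, and the equilibria in (b) are approximate and path-dependent. Unbounded drifts are not covered. Nor do we decide which weak equilibria are limits of exact Nash equilibria.
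\end{remark}

\section{Shadowing of a weighted empirical measure}\label{sec:tracking}

This section extends \cite[Prop.~4.1]{Mun} to particles carrying likelihood ratios. On a basis with independent Brownian motions $W^i$, let $u^i,v^i$ be $\R^d$-valued progressive processes bounded by $M$. Let $dX^i_t=u^i_t\,dt+\sqrt{2\kappa}\,dW^i_t$, and set
\begin{equation}\label{eq:weights}
 \theta^i:=\frac{v^i-u^i}{\sqrt{2\kappa}},\qquad
 \zeta^i:=\mathcal E\Big(\int_0^\cdot\theta^i_s\cdot dW^i_s\Big),\qquad
 \eta_t:=\avg\zeta^i_t\,\delta_{X^i_t},\qquad Z_t:=\eta_t(\T^d).
\end{equation}
Since $|\theta^i|^2\leq2M^2/\kappa$, we have $\E(\zeta^i_t)^2\leq e^{2M^2T/\kappa}$. The martingales $\zeta^i$ are orthogonal, whatever the dependence between the $\theta^i$. Hence
\begin{equation}\label{eq:moments}
 \|\zeta^i_t\|_2\leq C_\kappa,\qquad
 \|\zeta^i_t-\zeta^i_s\|_2\leq C_\kappa|t-s|^{1/2},\qquad
 \|Z_t-1\|_2\leq C_\kappa N^{-1/2}.
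\end{equation}
Let $m$ be a flow solving $\partial_tm=\kappa\Delta m-\diver(Vm)$ for a bounded progressive vector field $V$. Define the error and the flux mismatch by
\[
 z_t:=\eta_t-m_t,\qquad f(t):=\big\|\,\|z_t\|_*\big\|_2,\qquad
 \mathsf R_t(\Phi):=\avg\zeta^i_t\,v^i_t\cdot\Phi(X^i_t)-\ip{V_t\cdot\Phi}{m_t}.
\]

\begin{proposition}[Weighted shadowing]\label{prop:tracking}
Suppose that there are $\delta\geq0$ and a measurable process $D\geq0$ such that, for a.e.\ $t$,
\begin{equation}\label{eq:hyp}
 |\mathsf R_t(\Phi)|\leq\big(1+\Lip(\Phi)\big)D_t\ \text{ whenever }\|\Phi\|_\infty\leq1,
 \qquad \|D_t\|_2\leq C\big(f(t)+\delta\big).
\end{equation}
Then $\sup_{t\leq T}f(t)\leq C_\kappa\big(f(0)+r_{N,d}+\delta\big)$.
\end{proposition}

\begin{proof}
\emph{The Duhamel formula.} Fix $t$ and a smooth $\psi$, and let $\psi_s=P_{\kappa(t-s)}\psi$. In It\^o's formula for $\zeta^i_s\psi_s(X^i_s)$, the covariation term is $\zeta^i_s(v^i_s-u^i_s)\cdot\nabla\psi_s(X^i_s)\,ds$. It replaces the drift $u^i$ by $v^i$. Averaging over $i$ and subtracting the equation for $m$ gives
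\begin{equation}\label{eq:duhamel}
 \ip\psi{z_t}=\ip{\psi_0}{z_0}+\int_0^t\mathsf R_s(\nabla\psi_s)\,ds+\mathsf M_t(\psi),
\end{equation}
where
\[
 \mathsf M_t(\psi):=\avg\int_0^t\zeta^i_s\Big(\sqrt{2\kappa}\,\nabla\psi_s(X^i_s)+\psi_s(X^i_s)\,\theta^i_s\Big)\cdot dW^i_s .
\]

\emph{The noise.} For $\psi=e_j:=e^{2\pi ij\cdot x}$, $j\in\Z^d\setminus\{0\}$, we have $|\psi_s|\leq1$ and
\[
 \int_0^t2\kappa\|\nabla\psi_s\|_\infty^2\,ds=\int_0^t8\pi^2\kappa|j|^2e^{-8\pi^2\kappa|j|^2(t-s)}\,ds\leq1 .
\]
The It\^o isometry and \eqref{eq:moments} give $\E|\mathsf M_t(e_j)|^2\leq C_\kappa/N$, uniformly in $j$. Take $\tau=N^{-2/d}$ if $d\geq3$ and $\tau=N^{-1}$ otherwise. As in the Fourier proof of the matching theorem \cite{BL}, put
\[
 \mathsf N_t^2:=\sum_{j\neq0}\frac{e^{-8\pi^2|j|^2\tau}}{4\pi^2|j|^2}\,|\mathsf M_t(e_j)|^2 .
\]
The sum of the coefficients is at most $C$, $C\log(1+\tau^{-1})$ or $C\tau^{1-d/2}$, for $d=1$, $d=2$ and $d\geq3$ respectively. Therefore
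\begin{equation}\label{eq:noise}
 \sqrt\tau+\|\mathsf N_t\|_2\leq C_\kappa r_{N,d}.
\end{equation}

\emph{Closing the estimate.} Almost surely, \eqref{eq:duhamel} holds for all $e_j$. Let $\varphi$ be $1$-Lipschitz with mean zero. Summing the Fourier series of $P_\tau\varphi$ gives \eqref{eq:duhamel} for $\psi=P_\tau\varphi$. Its last term is at most $\mathsf N_t$ in modulus, because $\sum_j4\pi^2|j|^2|\widehat\varphi(j)|^2\leq1$. Using \eqref{eq:heat} and \eqref{eq:hyp}, and taking the supremum over $\varphi$, we obtain
\[
 \|z_t\|_*\leq\|z_0\|_*+C\sqrt\tau\,(Z_t+1)+\mathsf N_t+\frac C{\sqrt\kappa}\int_0^t\frac{D_s}{\sqrt{t-s}}\,ds .
\]
By Minkowski's inequality, \eqref{eq:moments} and \eqref{eq:noise}, the bounded function $f$ satisfies
\[
 f(t)\leq a+\frac C{\sqrt\kappa}\int_0^t\frac{f(s)}{\sqrt{t-s}}\,ds,
 \qquad a:=C_\kappa\big(f(0)+r_{N,d}+\delta\big).
\]
One iteration gives $f(t)\leq C\kappa^{-1/2}a+C\kappa^{-1}\int_0^tf$. Gr\"onwall's lemma concludes the proof.
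\end{proof}

\section{Construction of the two shadows}\label{sec:shadows}

Fix an arbitrary profile $\balpha$, and work under $\Prob^{\balpha}$ with $\rho$ as in Theorem~\ref{thm:direct}. We use the grid $s_k=kh$ with $h=T/N$, so that $\sqrt h\leq Cr_{N,d}$.

Given $m\in\Pp(\T^d)$, points $x^i$ and weights $w^i>0$ of sum one, an \emph{optimal splitting} is a family of nonnegative measures $\pi^i$ with
\begin{equation}\label{eq:splitting}
 \sum_i\pi^i=m,\qquad\pi^i(\T^d)=w^i,\qquad
 \sum_i\int\dm(y,x^i)\,\pi^i(dy)=d_1\Big(m,\sum_iw^i\delta_{x^i}\Big).
\end{equation}
We always use the Borel choice of Lemma~\ref{lem:selection}.

\subsection{The shadow flow}

\begin{proposition}\label{prop:flow}
There is a pair $(\nu,\beta)$, admissible against $\nu$ and starting from $m_0$, such that
\begin{equation}\label{eq:flow}
 \sup_{t\leq T}\|d_1(\mu^N_t,\nu_t)\|_2\leq C_\kappa\rho,
 \qquad\J(\nu,\beta\,|\,\nu)\leq\bar J(\balpha)+C_\kappa\rho .
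\end{equation}
\end{proposition}

\begin{proof}
\emph{The flow.} Set $\nu_0=m_0$. Given $\nu_{s_k}$, let $(\nu^i_{s_k})_i$ be its optimal splitting for the points $X^i_{s_k}$ and the weights $1/N$. On $[s_k,s_{k+1}]$ solve, for each $\omega$,
\[
 \partial_t\nu^i_t=\kappa\Delta\nu^i_t-\diver\big(b(\cdot,\nu_t,\alpha^i_t)\,\nu^i_t\big),
 \qquad\nu_t=\sum_i\nu^i_t .
\]
These are the forward equations of $N$ McKean--Vlasov diffusions whose drifts are bounded, measurable in time and Lipschitz in $(y,m)$. Picard iteration solves them, and shows that the solution is adapted. The sum $\nu$ is continuous across the grid times. Lemma~\ref{lem:average}, applied to $\Gamma_t=\sum_i\nu^i_t\otimes\delta_{\alpha^i_t}$, gives a field $\beta$ with
\begin{equation}\label{eq:beta}
\begin{split}
 b(\cdot,\nu_t,\beta_t)\,\nu_t&=\sum_ib(\cdot,\nu_t,\alpha^i_t)\,\nu^i_t,\\
 \ip{L(\cdot,\nu_t,\beta_t)}{\nu_t}&\leq\sum_i\ip{L(\cdot,\nu_t,\alpha^i_t)}{\nu^i_t}.
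\end{split}
\end{equation}
Thus $(\nu,\beta)$ is admissible against $\nu$.

\emph{Shadowing.} For $t\in[s_k,s_{k+1})$, put
\[
 c_t:=\sum_i\int\dm(y,X^i_t)\,\nu^i_t(dy)\geq d_1(\mu^N_t,\nu_t),
 \qquad\varpi_t:=\avg\dm(X^i_t,X^i_{s_k}).
\]
During one step, each of the $N$ diffusions moves by at most $C\sqrt h$ on average. Hence
\[
 c_t\leq d_1(\mu^N_{s_k},\nu_{s_k})+C\sqrt h+\varpi_t
 \leq d_1(\mu^N_t,\nu_t)+C\sqrt h+2\varpi_t,
 \qquad\|\varpi_t\|_2\leq C\sqrt h .
\]
We apply Proposition~\ref{prop:tracking} with $u^i=v^i=b(X^i,\mu^N,\alpha^i)$ and $m=\nu$, so that $\eta=\mu^N$. By \eqref{eq:beta},
\[
 \mathsf R_t(\Phi)=\sum_i\int\Big(b(X^i_t,\mu^N_t,\alpha^i_t)\cdot\Phi(X^i_t)-b(y,\nu_t,\alpha^i_t)\cdot\Phi(y)\Big)\nu^i_t(dy).
\]
So \eqref{eq:hyp} holds with $D_t=2Mc_t$ and $\delta=\sqrt h$. This proves the first bound in \eqref{eq:flow}, and also $\|c_t\|_2\leq C_\kappa\rho$.

\emph{The cost.} By \eqref{eq:beta} and (A1),
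\[
 \ip{L(\cdot,\nu_t,\beta_t)}{\nu_t}\leq\avg L(X^i_t,\mu^N_t,\alpha^i_t)+2Mc_t .
\]
The terminal costs differ by at most $2Md_1(\mu^N_T,\nu_T)$. Integrating and taking expectations proves the second bound.
\end{proof}

\subsection{The shadow deviations}
We now reverse the roles and pass actions from a measure to the players. Let $m,\nu\in\Pp(\T^d)$, let $\gamma:\T^d\to A$ be Borel, and let $(\pi^i)$ be the optimal splitting of $m$ for points $x^i$ and weights $w^i$. The \emph{attached actions} are
\begin{equation}\label{eq:attached}
 \mathsf a^i(m,\gamma,\bx,w):=\sel\big(x^i,\,m^N_{\bx},\,\gamma_\#\pi^i/w^i\big).
\end{equation}

\begin{lemma}\label{lem:attached}
Let $a^i$ be the attached actions and $c:=d_1(m,\sum_iw^i\delta_{x^i})+d_1(m^N_{\bx},\nu)$. Then, for $\|\Phi\|_\infty\leq1$,
\begin{align}
 \Big|\sum_iw^i\,b(x^i,m^N_{\bx},a^i)\cdot\Phi(x^i)-\ip{b(\cdot,\nu,\gamma)\cdot\Phi}m\Big|&\leq M\big(1+\Lip(\Phi)\big)c,\label{eq:att-flux}\\
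 \sum_iw^iL(x^i,m^N_{\bx},a^i)&\leq\ip{L(\cdot,\nu,\gamma)}m+Mc.\label{eq:att-cost}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:selector}, the difference in \eqref{eq:att-flux} equals
\[
 \sum_i\int\Big(b(x^i,m^N_{\bx},\gamma(y))\cdot\Phi(x^i)-b(y,\nu,\gamma(y))\cdot\Phi(y)\Big)\pi^i(dy).
\]
Both terms of the integrand contain the same action $\gamma(y)$. So (A1) and \eqref{eq:splitting} give the bound, without any regularity of $\gamma$. The proof of \eqref{eq:att-cost} is the same, using the inequality in \eqref{eq:selector}.
\end{proof}

\begin{proposition}\label{prop:deviation}
Let $\nu$ be the flow of Proposition~\ref{prop:flow}, and let $(m,\gamma)$ be admissible against $\nu$ on $(\Omega,(\F_t),\Prob^{\balpha})$. There are strategies $\hat\alpha^1,\dots,\hat\alpha^N$ such that
\[
 \avg J^i(\hat\alpha^i,\balpha^{-i})\leq\J(m,\gamma\,|\,\nu)+C_\kappa\rho .
\]
\end{proposition}

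\begin{proof}
\emph{The deviations.} We define the strategies together with their likelihood ratios. Let $\zeta^i_0=1$, and suppose that the $\zeta^i$ are defined up to time $s_k$. For $t\in[s_k,s_{k+1})$ set
\[
 w^i_t:=\frac{\zeta^i_{s_k}}{\sum_j\zeta^j_{s_k}},\qquad
 \hat\alpha^i_t:=\mathsf a^i\big(m_t,\gamma_t,(X^j_t)_j,w_t\big).
\]
Then extend $\zeta^i$ to $[s_k,s_{k+1}]$ by \eqref{eq:weights}, with
\[
 u^i_t=b(X^i_t,\mu^N_t,\alpha^i_t),\qquad v^i_t=b(X^i_t,\mu^N_t,\hat\alpha^i_t).
\]
Because the weights are frozen during each step, the definition is explicit. Each $\hat\alpha^i$ is progressive, and is therefore a strategy.

The profiles $\balpha$ and $(\hat\alpha^i,\balpha^{-i})$ differ only in their $i$-th entry, as functions on $\Omega$. Consequently $d\Prob^{(\hat\alpha^i,\balpha^{-i})}/d\Prob^{\balpha}=\zeta^i_T$, and
\begin{equation}\label{eq:average}
 \avg J^i(\hat\alpha^i,\balpha^{-i})
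 =\E\bigg[\int_0^T\avg\zeta^i_t\,L(X^i_t,\mu^N_t,\hat\alpha^i_t)\,dt+\ip{G(\cdot,\mu^N_T)}{\eta_T}\bigg].
\end{equation}
The expectation is under $\Prob^{\balpha}$. The identity is exact, so it accounts for every reaction of the other players.

\emph{Shadowing.} The error made by freezing and normalizing the weights is
\[
 \mathsf e_t:=\sum_i\Big|\frac{\zeta^i_t}N-w^i_t\Big|
 \leq\avg|\zeta^i_t-\zeta^i_{s_k}|+|Z_{s_k}-1| .
\]
By \eqref{eq:moments}, $\|\mathsf e_t\|_2\leq C_\kappa N^{-1/2}$. With $z=\eta-m$, we have
\[
 c_t:=d_1\Big(m_t,\sum_iw^i_t\delta_{X^i_t}\Big)+d_1(\mu^N_t,\nu_t)
 \leq\|z_t\|_*+\sqrt d\,\mathsf e_t+d_1(\mu^N_t,\nu_t).
\]
Replacing $\zeta^i_t/N$ by $w^i_t$ and using \eqref{eq:att-flux} gives
\[
 |\mathsf R_t(\Phi)|\leq M\big(1+\Lip(\Phi)\big)(c_t+\mathsf e_t).
\]
In view of \eqref{eq:flow}, condition \eqref{eq:hyp} holds with $\delta=C_\kappa\rho$. Also $f(0)\leq\rho$. Proposition~\ref{prop:tracking} yields
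\begin{equation}\label{eq:dev-track}
 \sup_{t\leq T}\big\|\,\|z_t\|_*\big\|_2+\sup_{t<T}\|c_t+\mathsf e_t\|_2\leq C_\kappa\rho .
\end{equation}

\emph{The cost.} By \eqref{eq:att-cost} and $|L|\leq M$,
\[
 \avg\zeta^i_t\,L(X^i_t,\mu^N_t,\hat\alpha^i_t)\leq\ip{L(\cdot,\nu_t,\gamma_t)}{m_t}+M(c_t+\mathsf e_t).
\]
Separating $G(\cdot,\mu^N_T)$ into its spatial mean and the remainder, we also get
\[
 \ip{G(\cdot,\mu^N_T)}{\eta_T}\leq\ip{G(\cdot,\nu_T)}{m_T}
 +M\big(\|z_T\|_*+|Z_T-1|+d_1(\mu^N_T,\nu_T)\big).
\]
Insert both bounds in \eqref{eq:average}, and apply \eqref{eq:moments}, \eqref{eq:flow} and \eqref{eq:dev-track}.
\end{proof}

\section{Comparison of the equilibria}\label{sec:comparison}

\begin{proof}[Proof of Theorem~\ref{thm:direct}]
Take $(\nu,\beta)$ from Proposition~\ref{prop:flow}. For every $(m,\gamma)$ admissible against $\nu$, the Nash property \eqref{eq:nash} and Proposition~\ref{prop:deviation} give
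\begin{equation}\label{eq:key}
 \bar J(\balpha)\leq\J(m,\gamma\,|\,\nu)+\eps+C_\kappa\rho .
\end{equation}
Together with \eqref{eq:flow}, this shows that $(\nu,\beta)$ is an $(\eps+C_\kappa\rho)$-equilibrium. The choice $(m,\gamma)=(\nu,\beta)$ in \eqref{eq:key} supplies the remaining inequality in \eqref{eq:close}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:converse}]
\emph{The profile.} Write $r=r_{N,d}$ and define
\[
 \alpha^i_t:=\mathsf a^i\big(\nu_t,\beta_t,(X^j_t)_j,(1/N)_j\big).
\]
Let $\balpha'$ differ from $\balpha$ in at most one entry. Under $\Prob^{\balpha'}$, apply Proposition~\ref{prop:tracking} with $u^i=v^i$ the drift of $X^i$ and with $m=\nu$. The deviating player changes the flux by at most $2M/N$. So \eqref{eq:att-flux} gives \eqref{eq:hyp} with $D_t=2M(d_1(\mu^N_t,\nu_t)+1/N)$, and
\begin{equation}\label{eq:conv-track}
 \sup_{t\leq T}\|d_1(\mu^N_t,\nu_t)\|_{L^2(\Prob^{\balpha'})}\leq C_\kappa r .
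\end{equation}
Taking $\balpha'=\balpha$ and using \eqref{eq:att-cost}, we obtain
\begin{equation}\label{eq:conv-upper}
 \bar J(\balpha)\leq\J(\nu,\beta\,|\,\nu)+C_\kappa r .
\end{equation}

\emph{Freezing the environment.} Fix strategies $\hat\alpha^1,\dots,\hat\alpha^N$, and let $\Prob^i=\Prob^{(\hat\alpha^i,\balpha^{-i})}$. Define $\widehat\Prob^i$ by the same Girsanov formula, with the drift of $X^i$ replaced by $b(X^i_t,\nu_t,\hat\alpha^i_t)$. By \eqref{eq:conv-track}, the relative entropy of $\Prob^i$ with respect to $\widehat\Prob^i$ is
\[
 \frac1{4\kappa}\,\E^{\Prob^i}\!\int_0^T\big|b(X^i_t,\mu^N_t,\hat\alpha^i_t)-b(X^i_t,\nu_t,\hat\alpha^i_t)\big|^2dt\leq C_\kappa r^2 .
\]
We replace $\mu^N$ by $\nu$ in the cost using \eqref{eq:conv-track}, and then change the measure using Pinsker's inequality. This gives
\begin{equation}\label{eq:frozen}
 J^i(\hat\alpha^i,\balpha^{-i})\geq\E^{\widehat\Prob^i}\bigg[\int_0^TL(X^i_t,\nu_t,\hat\alpha^i_t)\,dt+G(X^i_T,\nu_T)\bigg]-C_\kappa r .
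\end{equation}

\emph{Projection on the signal.} After modification on a $dt\otimes\Q$-null set, all the strategies are predictable for the product filtration before augmentation. Then $\widehat\Prob^i=\Prob^0(d\omega^0)\,\widehat\Prob^i_{\omega^0}$, where $\widehat\Prob^i_{\omega^0}$ is the Girsanov law on Wiener space with the drifts evaluated at $\omega^0$.

Let $\Gamma_t(\omega^0)$ be the average over $i$ of the laws of $(X^i_t,\hat\alpha^i_t)$ under $\widehat\Prob^i_{\omega^0}$. It involves the strategies only up to time $t$, so it is $(\F^0_t)$-progressive. By It\^o's formula, its first marginal $m_t$ solves the Fokker--Planck equation with flux $\int_Ab(y,\nu_t,a)\,\Gamma_t(dy,da)$, starting from $m^N_{\bx}$. Lemma~\ref{lem:average} gives a field $\gamma$ such that $(m,\gamma)$ is admissible against $\nu$ on $\Omega^0$. Its cost is at most the average of the expectations in \eqref{eq:frozen}. Hence
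\[
 \avg J^i(\hat\alpha^i,\balpha^{-i})\geq\J(m,\gamma\,|\,\nu)-C_\kappa r
 \geq\J(\nu,\beta\,|\,\nu)-\eps-C_\kappa r .
\]
With \eqref{eq:conv-upper}, this is the Nash property. Taking $\hat\alpha^i=\alpha^i$ completes the proof of \eqref{eq:close}.
\end{proof}

\section{The critical noise level}\label{sec:threshold}

\subsection{Convergence above the threshold}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}\textup{(a)}]
Let $Y^i_t=x^i+\int_0^t\alpha^i_s\,ds$ and $\nu^0_t=\frac1N\sum_i\delta_{Y^i_t}$. Lemma~\ref{lem:average}, applied to $\frac1N\sum_i\delta_{(Y^i_t,\alpha^i_t)}$, gives a field $\beta^0$ such that $(\nu^0,\beta^0)$ is admissible in the first-order game. Since $\E\,\dm(X^i_t,Y^i_t)\leq C\sqrt\kappa$,
\begin{equation}\label{eq:first-order}
 \E\,d_1(\mu^N_t,\nu^0_t)\leq C\sqrt\kappa,\qquad
 \J(\nu^0,\beta^0\,|\,\nu^0)\leq\bar J(\balpha)+C\sqrt\kappa .
\end{equation}

Let $(m,\gamma)$ be admissible in the first-order game, and let $\nu$ be the flow of Proposition~\ref{prop:flow}. The flow $\tilde m_t=P_{\kappa t}m_t$ solves
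\[
 \partial_t\tilde m_t=\kappa\Delta\tilde m_t-\diver P_{\kappa t}(\gamma_tm_t).
\]
Let $\Gamma_t$ be the law of $(y+\sqrt{2\kappa t}\,\xi,\gamma_t(y))$, where $y\sim m_t$ and $\xi$ is an independent standard Gaussian vector. Lemma~\ref{lem:average} gives a field $\tilde\gamma$ such that $(\tilde m,\tilde\gamma)$ is admissible against $\nu$ with viscosity $\kappa$. By (A1), \eqref{eq:flow} and \eqref{eq:first-order},
\[
 \J(\tilde m,\tilde\gamma\,|\,\nu)\leq\J(m,\gamma\,|\,\nu^0)+C\sqrt\kappa+C_\kappa r_{N,d}.
\]
Applying \eqref{eq:key} to $(\tilde m,\tilde\gamma)$ and using \eqref{eq:first-order} proves that $(\nu^0,\beta^0)$ is an $\eps'$-equilibrium. Finally, $\kappa\geq C_*/\log N$ implies $e^{C/\kappa}r_{N,d}\leq N^{C/C_*}r_{N,d}$. This tends to zero if $C_*>C\max\{d,2\}$.
\end{proof}

\subsection{Failure below the threshold}
When the noise is small, all $N$ players can be monitored at once with few false alarms. They can then sustain a behavior that each would abandon if she were anonymous.

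\begin{proof}[Proof of Theorem~\ref{thm:threshold}\textup{(b)}]
\emph{The game.} Take $T=1/8$, $\delta=1/32$, $c_*=\delta^2/(8T)$, and let $A$ be the closed unit ball. All players start at $0$. Choose a smooth $1$-periodic $\psi:\R\to[0,1]$ with $\psi=0$ on $[-\delta,\delta]$ and $\psi(T)=1$. Set $K=\|\psi'\|_\infty+\|\psi''\|_\infty$, $\phi(s)=\sin2\pi s$, and
\[
 L=\tfrac12|a|^2,\qquad G(x,m)=-\psi(x_1)+K\int\phi(y_1)\,m(dy).
\]
This $G$ is monotone, since $\ip{G(\cdot,m)-G(\cdot,m')}{m-m'}=0$.

Let $\xi^i$ be the real lift of the first coordinate of $X^i$, and let $\mathbf e$ be the first basis vector. Define
\[
 \tau:=T\wedge\inf\big\{t:\max_i|\xi^i_t|\geq\delta\big\},\qquad
 \alpha^i_t:=\mathbf e\,\mathbf 1_{\{t>\tau\}} .
\]
Under any profile, write $n^i$ for the first coordinate of $\sqrt{2\kappa}\,W^i$. For $\kappa\leq c_*/\log N$,
\begin{equation}\label{eq:tail}
 \Prob\Big(\sup_{t\leq T}|n^i_t|\geq\delta\Big)\leq2e^{-\delta^2/(4\kappa T)}\leq2N^{-2}.
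\end{equation}
Hence $\Prob^{\balpha}(\tau<T)\leq2/N$. On $\{\tau=T\}$ no control is used and $\xi^i_T=n^i_T$. Since $\E\phi(n^i_T)=0$, we get $J^i(\balpha)\leq C/N$.

\emph{Deviations.} Suppose that player $k$ uses an arbitrary strategy. Since $\psi(\xi^k_\tau)=0$, It\^o's formula gives $\E\psi(\xi^k_T)\leq K\,\E(T-\tau)$. For $j\neq k$ we have $\xi^j_T=n^j_T+T-\tau$. Moreover $\phi'\geq\pi$ on $[-\delta,\delta+T]\subset[-\frac16,\frac16]$. By \eqref{eq:tail},
\[
 \E\phi(\xi^j_T)\geq\E\phi(n^j_T)+\pi\,\E(T-\tau)-CN^{-2}=\pi\,\E(T-\tau)-CN^{-2}.
\]
The cost of player $k$ is therefore at least
\[
 K\Big(\pi\,\frac{N-1}N-1\Big)\E(T-\tau)-\frac CN\geq-\frac CN .
\]
So no player can gain more than $C/N$.

\emph{The mean field equilibria.} Let $(\nu,\beta)$ be an $\eps$-equilibrium with viscosity $\kappa$ or $0$. Compare it with the constant field $\gamma\equiv\mathbf e$. The term involving $\phi$ is the same in both costs, so
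\[
 \E\int\psi(y_1)\,\nu_T(dy)\geq1-\frac T2-C\sqrt\kappa-\eps .
\]
On the other hand, $\E\int\psi(y_1)\,\mu^N_T(dy)\leq\Prob^{\balpha}(\tau<T)\leq2/N$. For large $N$ it follows that $\eps+K\,\E\,d_1(\mu^N_T,\nu_T)\geq1/2$.
\end{proof}

\section{Extension to additive common noise}\label{sec:common}

Suppose that the public signal carries a Brownian motion $W^0$. Add $dw_t$ to \eqref{eq:sde}, where $w_t=\sigma_0W^0_t$ and $\sigma_0\in\R$. A mean field equilibrium is now defined on a basis carrying a Brownian motion $W^0$. Equation \eqref{eq:FP} is imposed in the moving frame: the image $\tilde m_t$ of $m_t$ under $x\mapsto x-w_t$ must solve
\[
 \partial_t\tilde m_t=\kappa\Delta\tilde m_t-\diver\big(b(\cdot+w_t,\nu_t,\gamma_t(\cdot+w_t))\,\tilde m_t\big).
\]

\begin{theorem}\label{thm:common}
Theorems~\ref{thm:direct} and~\ref{thm:converse} hold with additive common noise, with constants independent of $\sigma_0$.
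\end{theorem}

\begin{proof}
Translate all states and measures by $-w_t$. This preserves $\dm$ and $d_1$ and removes the common noise. The drift becomes $b(x+w_t,(\mathrm{id}+w_t)_\#m,a)$, and $L$, $G$ and the selector $\sel$ change in the same way. The new data are progressive for the public signal. For each $(t,\omega^0)$ they satisfy Assumption~\ref{ass} with the same $M$. Sections~\ref{sec:tracking}--\ref{sec:comparison} use (A1) and \eqref{eq:selector} only pointwise in $(t,\omega)$, so they apply to these data. Finally, $W^0$ is still an $(\F_t)$-Brownian motion under $\Prob^{\balpha}$, because the Girsanov density is driven by $B^1,\dots,B^N$ alone.
\end{proof}

\appendix

\section{Auxiliary lemmas}

\begin{lemma}[Selections]\label{lem:selection}
There is a Borel map $\sel$ satisfying \eqref{eq:selector}. An optimal splitting \eqref{eq:splitting} can be chosen as a Borel function of $(m,\bx,w)$.
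\end{lemma}

\begin{proof}
The set in (A2) is closed and convex, so it contains the $\lambda$-barycenter of $(b,L)(x,m,\cdot)$. The actions satisfying \eqref{eq:selector} therefore form a nonempty compact set, whose graph in $(x,m,\lambda)$ is closed. The Kuratowski--Ryll-Nardzewski theorem \cite[Thm.~18.13]{AB} gives $\sel$.

An optimal plan $\Pi$ between $m$ and $\sum_iw^i\delta_{x^i}$ can be chosen as a Borel function of its marginals \cite[Cor.~5.22]{Vil}. Set $\pi^i=w^i\,\Pi(\cdot\times\{x^i\})/\sum_{j:x^j=x^i}w^j$.
\end{proof}

\begin{lemma}[Averaging of actions]\label{lem:average}
Let $\nu$ be a flow, and let $\Gamma$ be a progressive $\Pp(\T^d\times A)$-valued process with first marginal $m_t$. There is a field $\gamma$ such that
\[
 b(y,\nu_t,\gamma_t(y))\,m_t(dy)=\int_Ab(y,\nu_t,a)\,\Gamma_t(dy,da),
 \qquad
 \ip{L(\cdot,\nu_t,\gamma_t)}{m_t}\leq\int L(y,\nu_t,a)\,d\Gamma_t .
\]
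\end{lemma}

\begin{proof}
A probability kernel with values in a product of Polish spaces has a disintegration that is jointly measurable in the parameter \cite[Chap.~1]{Kal}. Write $\Gamma_t(dy,da)=m_t(dy)\Lambda_t(y,da)$ in this way, and take $\gamma_t(y)=\sel(y,\nu_t,\Lambda_t(y,\cdot))$.
\end{proof}

\section{Optimality of the rate}

\begin{proof}[Proof of Proposition~\ref{prop:optimal}]
Let $A$ be the closed unit ball, $b=a$, and $\phi(x)=\sin(2\pi x_1)/(2\pi)$. By the Gaussian upper bound \cite{Aro}, every solution of the Fokker--Planck equation with $\kappa=1$ and drift bounded by $1$ has, at time $T$, a density bounded by some $R=R(d,T)$. Let $\mathcal K$ be the set of probability densities bounded by $R$. The points within distance $4\vartheta_N$ of $N$ given points have mass at most $1/2$ under any element of $\mathcal K$, if $\vartheta_N=c_1N^{-1/d}$ with $c_1$ small. Hence
\begin{equation}\label{eq:quant}
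 g(m^N_{\bx})\geq2\vartheta_N\quad\text{for all }\bx,
 \qquad\text{where }g(m):=\inf_{m'\in\mathcal K}d_1(m,m').
\end{equation}

(a) Take $L=|a|$ and $G=0$. The zero profile is an exact Nash equilibrium, and under it $\mu^N_T$ is the empirical measure of $N$ independent samples from $P_T\delta_0$. An $\eps$-equilibrium satisfies $\E\int_0^T\ip{|\beta_t|}{\nu_t}\,dt\leq\eps$. Duhamel's formula and \eqref{eq:heat} then give $\E\,d_1(\nu_T,P_T\delta_0)\leq\eps$.

It remains to see that $\E\,d_1(\mu^N_T,P_T\delta_0)\geq c\,r_{N,d}$. For $d\geq3$ this is \eqref{eq:quant}. For $d=1$, test against $\phi$ and use the central limit theorem. For $d=2$ we use the version of the Ajtai--Koml\'os--Tusn\'ady bound in \cite[Lem.~B.3]{Mun}: for large $N$, the empirical measures of two independent $N$-samples from $P_T\delta_0$ are at expected distance at least $c\sqrt{\log N/N}$. The triangle inequality concludes.

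(b) Take $L=0$ and
\[
 G_N(x,m)=\big(\min\{g(m),2\vartheta_N\}-\vartheta_N\big)\,\phi(x).
\]
These costs are bounded and Lipschitz uniformly in $N$. By \eqref{eq:quant}, $G_N=\vartheta_N\phi$ on every empirical measure. The $N$-player game thus consists of $N$ separate copies of the problem of minimizing $\E\phi(X_T)$. Their optimal feedbacks form an exact Nash equilibrium, with $\E\ip\phi{\mu^N_T}=-v$ for a number $v$ independent of $N$. A small constant drift in the direction $-\mathbf e$ shows that $v>0$.

In the mean field game, $\nu_T\in\mathcal K$, so $G_N(\cdot,\nu_T)=-\vartheta_N\phi$. Comparison with the zero field gives $\E\ip\phi{\nu_T}\geq-\eps/\vartheta_N$ for every $\eps$-equilibrium. Therefore $\E\,d_1(\mu^N_T,\nu_T)\geq v-\eps/\vartheta_N$. This is at least $v/2$ when $\eps\leq v\vartheta_N/2$.
\end{proof}

\end{document}
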